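\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\numberwithin{equation}{section}

\renewcommand{\phi}{\varphi}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\aand}{\textrm{\ \ and\ \ }}

\begin{document}

\title[Collisions of hard balls]{Collisions of hard balls of arbitrary
radii in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We estimate the number of elastic collisions of $n$ hard balls moving
freely in a Euclidean space. For equal masses it is at most
$\exp(Cn\log^2n)$, where $C$ depends neither on the dimension nor on the
radii. The earlier estimates uniform in the dimension had an exponent of
order $n^2\log n$ for equal radii and $n^4\log n$ for arbitrary radii.
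In view of the known examples, the logarithm of the maximal number of
collisions is $n^{1+o(1)}$. The same holds if the ratio of the masses is
bounded.
\end{abstract}

\section{Introduction}\label{sec_intro}

Finitely many hard balls in a Euclidean space collide only finitely many
times. This was proved by Vaserstein \cite{V} and Galperin \cite{G}, in
answer to a question of Sinai. How fast the number of collisions can
grow with the number $n$ of balls is much less clear. The system is a
billiard in the complement of $n(n-1)/2$ convex cylinders, and the usual
way to estimate the number of reflections is by induction on the number
of these obstacles. Burago, Ferleger and Kononenko obtained in
\cite{BFK1} and \cite{BFK2} the bounds
\begin{equation}\label{bfk}
\big(32\sqrt\mu\,\rho\,n^{3/2}\big)^{n^2}\aand
\big(400\mu n^2\big)^{2n^4},
\end{equation}
where $\mu$ is the largest ratio of masses and $\rho$ is the largest
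ratio of radii. Both are valid in every dimension.

Examples are far below these numbers. Burdzy and Duarte \cite{BD} found
a trajectory with $n^3/27$ collisions, and Burago and Ivanov \cite{BI}
found one with $2^{\lfloor n/2\rfloor}$ collisions in $\R^3$. Recently
Qiu \cite{Q} gave an exponential example in the plane. Burago and Ivanov
pointed out the gap between their example and (\ref{bfk}), and suggested
narrowing it from above. For identical balls in a fixed dimension $d$
this was done by Burdzy \cite{B}, whose bound is $n^{O(5^dn)}$. However,
such a bound is of no use when the dimension is high, and it does not
cover balls of different sizes. In those cases, as far as we know,
(\ref{bfk}) has remained the best estimate. Thus it was open whether the
right power of $n$ in the exponent is 1, 2, or (for arbitrary radii) as
large as 4. We show that it is 1.

Our approach has some resemblance to the work of Blokh, Misiurewicz and Sim\'anyi
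\cite{BMS} on rotation sets of billiards. There a trajectory piece is
recorded by its type, the sequence of obstacles that it hits, and is
recognized as the shortest path of this type (\cite{BMS}, Theorem~2.2
and Corollary~2.4; minimality of length is also basic in \cite{BFK1}).
Long pieces are concatenations of admissible blocks, their averages are
convex combinations of the averages over the blocks, and each new block
is chosen so that it points against a given vector (\cite{BMS},
Lemmas~3.4 and~3.5).

In \cite{BMS} these tools produce trajectories. Our aim is to exclude
trajectories. Take the velocity as the displacement and the accumulated
impulse as the time. Then the average over a piece is a convex
combination of the normals to the obstacles of its type. Suppose that
certain obstacles occur in every block of a long concatenation, and let
$c$ be a positive combination of their normals. Comparison with other
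paths of the same type shows that the averages cannot keep pointing along
$c$. Hence some collision has a normal that, up to a small error, makes a
non-acute angle with $c$. We add the corresponding obstacle to our list
and repeat.

The gain over the usual induction comes from the choice of $c$. We take
the Gaussian barycenter of the set of velocities that move away from all
listed obstacles. Then each step removes a fixed fraction of the measure
of this set, as in the center of gravity method of Levin \cite{L} and
Newman \cite{N}. For equal masses, a sorting argument shows that the
velocities that separate \emph{all} pairs of balls have measure at least
$1/n!$, in every dimension. Therefore only $O(n\log n)$ steps are
possible, although there may be about $n^2$ obstacles.

Arbitrary radii cause an additional difficulty. Small balls can circle
around each other many times while the large ones hardly move, so their
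normals cannot be treated as constant. We deal with this by gathering
such balls into clusters. Section~\ref{sec_prelim} contains the facts
about trajectories that we need and Section~\ref{sec_large} the facts
about the Gaussian measure. The inductive step is made in
Section~\ref{sec_adm}, and in Section~\ref{sec_results} we count the
steps.

Our main results are the following. Let the ratio of any two masses be at
most an integer $\mu$, and let the radii be arbitrary. Then $n$ balls in
$\R^d$ have fewer than
$$\exp\big(300\min(\mu,d)\,n\log^2(100\mu n)\big)$$
collisions (Theorem~\ref{main}). They also have fewer than
$(100\mu n)^{81\cdot4^dn}$ collisions (Theorem~\ref{fixed}), which
extends Burdzy's estimate, with other constants, to arbitrary radii and
masses. Consequently, for fixed $\mu$ the logarithm of the maximal number
of collisions is $n^{1+o(1)}$, uniformly in $d\ge3$
(Corollary~\ref{exponent}). We have not tried to optimize the constants,
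and we do not determine the logarithmic factors.

We conjecture that for equal masses $\log^2n$ can be replaced by
$\log n$.

\section{Preliminary results - trajectories}\label{sec_prelim}

Consider $n\ge2$ balls in $\R^d$ with radii $r_i>0$ and masses
$m_i\in[1,\mu]$, where $\mu$ is an integer. Throughout the paper
$$R=100\mu n\aand\kappa=\min(\mu,d),$$
and logarithms are natural. In $\R^d$ we denote the scalar product by a
dot and the norm by $|\cdot|$. In the space $X=(\R^d)^n$ we use the
scalar product $\langle y,y'\rangle=\sum m_i\,y_i\cdot y'_i$ and the
corresponding norm $\|\cdot\|$. Gradients and orthogonal projections in
$X$ refer to this product.

For a pair $e=\{i,j\}$ of different indices set $r_e=r_i+r_j$ and
$g_e(y)=|y_i-y_j|$. The function $g_e$ is convex, so the \emph{obstacle}
$O_e=\{g_e\le r_e\}$ is convex. A \emph{configuration} is a point
$q\in X$ with $g_e(q)\ge r_e$ for all $e$. For such a point we write
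$u_{ij}(q)=(q_i-q_j)/|q_i-q_j|$ and $\nu_e(q)=\nabla g_e(q)$, and we call
$\nu_e(q)$ the \emph{normal} of $e$. We have
$$\langle y,\nu_e(q)\rangle=(y_i-y_j)\cdot u_{ij}(q)\aand
|y_i-y_j|\le\sqrt2\,\|y\|,$$
so $\|\nu_e(q)\|\le\sqrt2$.

A \emph{trajectory} is a continuous piecewise linear map $x$ from a
compact interval to the set of configurations, with velocity $v=\dot x$
and finitely many break points, called \emph{collisions}. At a collision
time $t$ exactly one pair $e$ satisfies $g_e(x(t))=r_e$, and
\begin{equation}\label{law}
v(t+)-v(t-)=\lambda\,\nu_e(x(t)),\qquad\|v(t+)\|=\|v(t-)\|,
\end{equation}
where $\lambda>0$ is the \emph{impulse}. We say that $e$ \emph{collides}
at $t$. The sequence of colliding pairs is the \emph{type} of the
trajectory. As usual, simultaneous collisions are excluded and tangencies
are not counted. A trajectory run backwards is again a trajectory, with
the same impulses.

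We fix a trajectory with at least one collision and rescale the time so
that $\|v\|=1$. The centers of the balls stay in the linear span of their
initial positions and velocities. Since our bounds are non-decreasing in
$d$, we may assume that $d\le2n$.

A \emph{block} is a nondegenerate closed time interval $J$ whose
endpoints are not collision times. We denote by $|J|$ its length and by
$\Lambda(J)$ the sum of the impulses in $J$, and we set
$$\ell(J)=\Lambda(J)\,|J|.$$
For $e=\{i,j\}$ let $z_e=x_i-x_j$ (the order of $i,j$ will not matter).
By (\ref{law}), any two values of $\dot z_e$ on $J$ differ by at most
$2\Lambda(J)$.

We begin with a quantitative form of the minimality property used in
\cite{BMS}. It says in particular that a path with the same endpoints as
the trajectory, visiting the same obstacles in the same order, cannot be
shorter.

\begin{lemma}\label{shortest}
Let the collisions in a block $[s,t]$ have times $t_k$, pairs $e_k$ and
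impulses $\lambda_k$. Then the length of any piecewise smooth path
$y:[s,t]\to X$ is at least
$$t-s+\langle v,y-x\rangle\Big|_s^t
-\sum_k\lambda_k\big(g_{e_k}(y(t_k))-r_{e_k}\big).$$
\end{lemma}

\begin{proof}
The length of $y$ is at least $\int_s^t\langle v,\dot y\rangle$.
Integrating by parts, we see that this integral is equal to
$$t-s+\langle v,y-x\rangle\Big|_s^t
-\sum_k\lambda_k\big\langle\nu_{e_k}(x(t_k)),y(t_k)-x(t_k)\big\rangle.$$
By the convexity of $g_{e_k}$, the $k$-th scalar product in the sum does
not exceed $g_{e_k}(y(t_k))-r_{e_k}$.
\end{proof}

We will compare the trajectory with the paths obtained by pushing it down
the gradient of a convex function. For a function $H$ on $X$ we write
$\dot H(t)$ for the derivative of $H(x(t))$.

\begin{lemma}\label{convex}
If $H$ is convex on $X$ and smooth near the trajectory, then in the
notation of Lemma~\ref{shortest}
$$\dot H(t)-\dot H(s)\ge\sum_k\lambda_k
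\big\langle\nabla H(x(t_k)),\nu_{e_k}(x(t_k))\big\rangle.$$
\end{lemma}

\begin{proof}
Let $y=x-\delta\nabla H(x)$ with a small $\delta>0$. Since the Hessian of
$H$ is non-negative, the length of $y$ is at most $t-s+O(\delta^2)$. We
apply Lemma~\ref{shortest}, divide by $\delta$ and let $\delta$ go to 0.
\end{proof}

Of course, this inequality can also be checked by differentiation.

\begin{corollary}\label{return}
If a pair $e$ collides in a block $J=[s,t]$, then
$\dot g_e(s)\le2\Lambda(J)$ and $\dot g_e(t)\ge-2\Lambda(J)$.
\end{corollary}

\begin{proof}
By (\ref{law}), $\dot g_e$ is negative just before the collision and
positive just after it. The scalar product of two normals is at least
$-2$. It remains to apply Lemma~\ref{convex} to $g_e$ on both sides of
the collision.
\end{proof}

Another useful convex function is
$$M_A=\sum_{\{i,j\}\subset A}m_im_j\,g_{\{i,j\}},$$
where $A$ is a set of indices. It is the particle version of the
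interaction Morawetz functional (see \cite{CKSTT}).

\begin{lemma}\label{morawetz}
At every configuration, each of the $n$ components of $\nabla M_A$ has
length at most $\mu n$, the components with indices outside $A$ vanish,
and $\langle\nabla M_A,\nu_e\rangle\ge2$ for all $e\subset A$.
\end{lemma}

\begin{proof}
For $i\in A$ the $i$-th component is $\sum_{k\in A\setminus\{i\}}m_ku_{ik}$.
If $e=\{i,j\}\subset A$, then
$$\langle\nabla M_A,\nu_e\rangle=m_i+m_j+\sum_{k\in A\setminus e}
m_k(u_{ik}-u_{jk})\cdot u_{ij}.$$
Every term of the last sum is non-negative, because the distance to the
$k$-th center is a convex function on $\R^d$.
\end{proof}

The behavior of a pair that collides repeatedly in a block $J$ depends on
how $r_e$ compares with $\ell(J)$. If $r_e$ is much larger, then the
normal is almost constant.

\begin{lemma}\label{frozen}
Assume that a pair $e$ collides at times $s<t$ in a block $J$, and
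$\ell=\ell(J)\le r_e$. Then for all $t',t''\in[s,t]$ we have
$$g_e(x(t'))\le r_e+\ell\aand
\|\nu_e(x(t'))-\nu_e(x(t''))\|\le8\sqrt{\ell/r_e}.$$
\end{lemma}

\begin{proof}
On $[s,t]$ the derivative $\dot z_e$ differs from its mean by at most
$2\Lambda(J)$. Hence $z_e$ differs by at most $\ell$ from the affine
function with the same values at $s$ and $t$. This function traces a
chord of the sphere of radius $r_e$, which gives the first inequality.

Let $2h$ be the length of the chord. At the time $(s+t)/2$ we get
$r_e\le|z_e|\le\sqrt{r_e^2-h^2}+\ell$, so $h^2\le2r_e\ell$. Thus
$$|z_e(t')-z_e(t'')|\le2h+2\ell\le5\sqrt{r_e\ell}.$$
The radial projection to the sphere of radius $r_e$ does not increase
distances between points outside it. Therefore the unit vectors
$z_e/|z_e|$ at $t'$ and $t''$ differ by at most $5\sqrt{\ell/r_e}$, and
the normals by at most $\sqrt2$ times this.
\end{proof}

In the opposite case the two balls travel together. We will say that a
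pair $e$ is \emph{tight} on a block $J$ if everywhere on $J$
$$|\dot z_e|\le5\Lambda(J)\aand|z_e|\le5\ell(J).$$

\begin{lemma}\label{tight}
A pair that is tight on a block is tight on every larger block. If a pair
$e$ collides in each of $k+2$ blocks $J_i$ with disjoint interiors, and
$r_e\le k^2\ell(J_i)$ for every $i$, then $e$ is tight on every block
containing all of them.
\end{lemma}

\begin{proof}
If $e$ is tight on $J$ and $J\subset J'$, then on $J'$ we have
$$|\dot z_e|\le5\Lambda(J)+2\big(\Lambda(J')-\Lambda(J)\big)\le5\Lambda(J'),$$
and therefore $|z_e|\le5\ell(J)+5\Lambda(J')(|J'|-|J|)\le5\ell(J')$.

For the second statement, number the blocks from left to right and let
$J$ contain them all. Let $e$ collide at $s\in J_1$ and $t\in J_{k+2}$.
By the Cauchy--Schwarz inequality,
$$\Lambda(J)(t-s)\ge\Big(\sum_{i=2}^{k+1}\sqrt{\ell(J_i)}\Big)^2\ge r_e.$$
The mean of $\dot z_e$ over $[s,t]$ has length at most
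$2r_e/(t-s)\le2\Lambda(J)$. Hence on $J$ we have
$|\dot z_e|\le4\Lambda(J)$ and $|z_e|\le r_e+4\ell(J)\le5\ell(J)$.
\end{proof}

\section{The set of expanding velocities is large}\label{sec_large}

In this section there is no dynamics. We fix a configuration $q$ and
denote by $C(q)$ the convex hull of the normals $\nu_e(q)$ of all pairs,
whether they touch or not. For a finite set $\Phi\subset C(q)$ let
$$K(\Phi)=\{y\in X:\langle y,\phi\rangle\ge R^{-2}
\text{ for all }\phi\in\Phi\}.$$
Let $\gamma$ be the standard Gaussian measure of the Euclidean space $X$.
With respect to $\gamma$ the components $y_i$ are independent, and $y_i$
has covariance $1/m_i$ times the identity.

We first estimate the measure of the cone
$$K_0=\{y\in X:(y_i-y_j)\cdot(q_i-q_j)\ge0\text{ for all }i,j\}.$$
The argument rests on the familiar monotonicity of optimal assignments.

\begin{lemma}\label{sort}
We have $\gamma(K_0)\ge1/(\mu n)!$.
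\end{lemma}

\begin{proof}
Let $w_{ik}$, where $1\le i\le n$ and $1\le k\le\mu$, be independent
standard Gaussian vectors in $\R^d$. Consider the event that
\begin{equation}\label{mono}
(w_{ik}-w_{jl})\cdot(q_i-q_j)\ge0\text{\ \ for all }i,j,k,l.
\end{equation}
Any $\mu n$ vectors can be arranged so that (\ref{mono}) holds. Indeed,
take an arrangement that maximizes $\sum w_{ik}\cdot q_i$; if one of the
inequalities failed, a transposition would increase the sum. Since the
distribution of $(w_{ik})$ is invariant under permutations, (\ref{mono})
has probability at least $1/(\mu n)!$.

Since $1/\mu\le1/m_i\le1$, there are numbers $p_{ik}\ge0$ with
$\sum_kp_{ik}=1$ and $\sum_kp_{ik}^2=1/m_i$. The vector $y$ with
components $y_i=\sum_kp_{ik}w_{ik}$ has distribution $\gamma$. Averaging
(\ref{mono}) with the weights $p_{ik}p_{jl}$, we see that (\ref{mono})
implies $y\in K_0$.
\end{proof}

Set $\xi=\frac12R^{-2}\nabla M_{\{1,\dots,n\}}(q)$. By
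Lemma~\ref{morawetz},
\begin{equation}\label{xi}
\|\xi\|\le1/4\aand\langle\xi,\phi\rangle\ge R^{-2}
\text{\ \ for all }\phi\in C(q).
\end{equation}

\begin{proposition}\label{large}
For every finite $\Phi\subset C(q)$ we have
$\gamma(K(\Phi))\ge R^{-3\kappa n}$.
\end{proposition}

\begin{proof}
By (\ref{xi}), $K(\Phi)$ contains $K_0+\xi$. By the Cauchy--Schwarz
inequality,
$$\gamma(K_0)=\int_{K_0+\xi}\exp\big(\langle y,\xi\rangle-\|\xi\|^2/2\big)
\,d\gamma(y)\le\gamma(K_0+\xi)^{1/2}\exp\big(\|\xi\|^2/2\big).$$
Together with Lemma~\ref{sort}, this gives
$\gamma(K(\Phi))\ge R^{-2\mu n}$.

The set $K(\Phi)$ also contains the ball with center $2\xi$ and radius
$R^{-2}/2$. This ball lies in the unit ball, where the density of
$\gamma$ is at least $5^{-nd}$, and it contains a cube with side
$R^{-2}/\sqrt{nd}$. Since $5\sqrt{nd}\le5\sqrt2\,n\le R$, we get
$\gamma(K(\Phi))\ge R^{-3nd}$.
\end{proof}

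Let $c(\Phi)$ be the barycenter of the restriction of $\gamma$ to
$K(\Phi)$.

\begin{lemma}\label{center}
We have $\|c(\Phi)\|\le R$ and $c(\Phi)=\sum_{\phi\in\Phi}\alpha_\phi\phi$,
where $\alpha_\phi\ge0$ and $\sum\alpha_\phi\le R^3$.
\end{lemma}

\begin{proof}
Write $K=K(\Phi)$ and $c=c(\Phi)$. By Jensen's inequality,
$$\exp\big(\|c\|^2\big)\le\frac1{\gamma(K)}\int_K\exp\langle c,y\rangle\,
d\gamma(y)\le\frac{\exp(\|c\|^2/2)}{\gamma(K)}.$$
By Proposition~\ref{large}, $\|c\|^2\le6\mu n\log R\le R^2$.

If $\langle w,\phi\rangle\ge0$ for all $\phi\in\Phi$, then $K+sw\subset K$
for $s\ge0$. Hence the derivative of $\gamma(K+sw)$ at $s=0$, which is
$-\gamma(K)\langle c,w\rangle$, is not positive. By the Farkas Lemma, $c$
is a combination of the elements of $\Phi$ with non-negative
coefficients. Finally, by (\ref{xi}),
$R^{-2}\sum\alpha_\phi\le\langle c,\xi\rangle\le R$.
\end{proof}

The next lemma is the log-concave version of Gr\"unbaum's inequality
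\cite{Gr}, for which see \cite{CN}. We include the short proof. It uses
Pr\'ekopa's theorem \cite{P}, which states that the integral of a
log-concave function over some of its variables is a log-concave function
of the remaining ones.

\begin{lemma}\label{cut}
If $\psi\in C(q)$ and $\langle c(\Phi),\psi\rangle\le R^{-2}$, then
$\gamma(K(\Phi\cup\{\psi\}))\le\frac23\gamma(K(\Phi))$.
\end{lemma}

\begin{proof}
By (\ref{xi}), $\psi\ne0$. Consider $Y=\langle y,\psi\rangle$ as a random
variable on $K(\Phi)$ with the normalized measure $\gamma$. Its
distribution function $f$ is continuous, and it is log-concave by
Pr\'ekopa's theorem. Since $f(Y)$ is uniformly distributed on $[0,1]$,
the mean of $\log f(Y)$ is $-1$. The mean of $Y$ is at most $R^{-2}$, so
Jensen's inequality gives $f(R^{-2})\ge\exp(-1)>1/3$.
\end{proof}

\section{Admissible blocks}\label{sec_adm}

We now describe the information that will be carried through the
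induction. Let $F$ be a forest with vertices $1,\dots,n$. We call its
components \emph{clusters}. A pair is \emph{internal} if it is contained
in a cluster and \emph{external} otherwise. Let $P_F$ be the orthogonal
projection of $X$ onto the subspace of vectors that are constant on each
cluster. It replaces $y_i$ by the mean over the cluster of $i$, weighted
by the masses. Note that $P_F\nu_e(q)=0$ if $e$ is internal.

A \emph{link} is a triple $L=(i,j,A)$, where $A$ is a set of indices,
$i\in A$, $j\notin A$ and $r_i\le r_j$. We set $e(L)=\{i,j\}$ and
$$\phi_L(q)=\sum_{a\in A}\frac{m_a}{m_A}\,\nu_{\{a,j\}}(q)\in C(q),
\text{\ \ where\ \ }m_A=\sum_{a\in A}m_a.$$
One should think of a link as a collision between the ball $j$ and the
whole set $A$. A \emph{scheme} $(F,\cL)$ consists of a forest $F$ and a
set $\cL$ of links, no two of which have both the same $j$ and the same
$A$. For a scheme we write $\Phi(q)=\{\phi_L(q):L\in\cL\}$.

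A block $J$ is \emph{admissible} for a scheme $(F,\cL)$ if
\begin{enumerate}
\item\label{adm1} $J$ contains a collision, and for each $L\in\cL$ the
pair $e(L)$ collides in $J$,
\item\label{adm2} each edge of $F$ is tight on $J$,
\item\label{adm3} there is a point $q\in x(J)$, called a \emph{base
point}, such that $\gamma(K(\Phi(q)))\le(2/3)^{|\cL|}$ and
$$\big\|P_F\big(\phi_L(q)-\nu_{e(L)}(q)\big)\big\|\le R^{-7}
\text{\ \ for all }L\in\cL.$$
\end{enumerate}
By Lemma~\ref{tight}, a block that contains an admissible block is
admissible. Condition (\ref{adm3}) is preserved when an edge is added to
$F$. By (\ref{adm2}), on an admissible block $J$ every internal pair $e$
satisfies
\begin{equation}\label{cluster}
|\dot z_e|\le5n\Lambda(J)\aand|z_e|\le5n\ell(J).
\end{equation}

For the rest of this section let $J$ be a concatenation of $R^{26}$
consecutive blocks admissible for $(F,\cL)$. We write $\ell=\ell(J)$ and
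$P=P_F$. Until Theorem~\ref{step} we assume that
\begin{equation}\label{big}
r_e>R^{16}\ell\text{\ \ for every external pair $e$ that collides in $J$.}
\end{equation}

Divide $J$ into $R^2$ groups of $R^{24}$ blocks. At most $n(n-1)<R^2$
groups contain the first or the last collision in $J$ of some pair. Let
$I$ be a group that contains no such collision. Then every pair that
collides in $I$ collides in $J$ both before and after $I$. Let $q$ be a
base point of the first block of $I$, and let $c=c(\Phi(q))$. By
Lemma~\ref{frozen}, every external pair $e$ that collides in $I$
satisfies
\begin{equation}\label{const}
g_e(x(t))\le r_e+\ell\aand\|\nu_e(x(t))-\nu_e(q)\|\le R^{-7}
\text{\ \ for all }t\in I.
\end{equation}

The following proposition is the main point of the paper.

\begin{proposition}\label{turn}
There is an external pair $e$ that collides in $I$ and satisfies
$\langle Pc,\nu_e(q)\rangle\le R^{-2}/2$.
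\end{proposition}

\begin{proof}
Suppose that there is no such pair. We will show that the impulses grow
exponentially from block to block, and then that the conservation of
energy forbids this.

By Lemma~\ref{center}, $c=\sum_{L\in\cL}\alpha_L\phi_L(q)$ with
$\alpha_L\ge0$ and $\sum\alpha_L\le R^3$. Let $\sum'$ denote the sum over
those links for which $e(L)$ is external. These pairs collide in $I$, so
(\ref{const}) applies to them. Set
$\zeta=\sum'\alpha_L\nu_{e(L)}(q)$. By condition (\ref{adm3}),
$$\|\zeta\|\le\sqrt2\,R^3\aand\|Pc-P\zeta\|\le R^{-4}.$$
Let $M$ be the sum of the functions $M_A$ over all clusters $A$. We
define two convex functions on $X$ by
\begin{align*}
G(y)&=\langle P\zeta,y\rangle+R^{-3}M(y),\\
H(y)&={\sum}'\alpha_Lg_{e(L)}(y)+\langle\zeta,Py-y\rangle+R^{-3}M(y).
\end{align*}
We have $\nabla H-\nabla G=\sum'\alpha_L(\nu_{e(L)}-\nu_{e(L)}(q))$. By
(\ref{const}), this vector has norm at most $R^{-4}$ on $x(I)$.

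Consider a collision of a pair $e$ in $I$, and let $\nu$ be the normal of
$e$ at this moment. If $e$ is internal, then
$\langle P\zeta,\nu\rangle=0$, so $\langle\nabla G,\nu\rangle\ge2R^{-3}$
by Lemma~\ref{morawetz}. If $e$ is external, then our assumption and
(\ref{const}) give
$\langle P\zeta,\nu\rangle\ge R^{-2}/2-2\sqrt2\,R^{-4}$. By
Lemma~\ref{morawetz}, $\langle\nabla M,\nu\rangle\ge-2\mu n=-R/50$, so
again $\langle\nabla G,\nu\rangle\ge2R^{-3}$. In both cases
$\langle\nabla H,\nu\rangle\ge R^{-3}$. Thus, by Lemma~\ref{convex}, for
every block $[s,t]\subset I$ we have
\begin{equation}\label{incr}
\dot G(t)-\dot G(s)\ge2R^{-3}\Lambda([s,t])\aand
\dot H(t)-\dot H(s)\ge R^{-3}\Lambda([s,t]).
\end{equation}

On the other hand, let $J'=[s,t]$ be one of the admissible blocks forming
$I$. By Corollary~\ref{return}, $\dot g_{e(L)}(s)\le2\Lambda(J')$ for all
$L\in\cL$. By (\ref{cluster}),
$$\|Pv(s)-v(s)\|\le5n\sqrt{\mu n}\,\Lambda(J')\aand
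|\dot M(s)|\le\tfrac52\mu^2n^3\Lambda(J').$$
Therefore
\begin{equation}\label{small}
\dot H(s)\le\big(2R^3+5\sqrt2\,n\sqrt{\mu n}\,R^3+1\big)\Lambda(J')
\le R^5\Lambda(J').
\end{equation}

Let $s_0$ be the endpoint that separates the first $R^{24}/2$ blocks of
$I$ from the others. The facts used in (\ref{incr}) and (\ref{small})
remain true if the time is reversed, while $\dot H$ changes its sign.
Hence we may assume that $\dot H(s_0)\ge0$. Let $s_1<s_2<\dots$ be the
right endpoints of the $R^{24}/2$ blocks that follow $s_0$, and set
$\Lambda_k=\Lambda([s_0,s_k])$. For $1\le k<R^{24}/2$ we have
$\Lambda_k>0$ and
$$R^{-3}\Lambda_k\le\dot H(s_k)\le R^5(\Lambda_{k+1}-\Lambda_k),$$
that is, $\Lambda_{k+1}\ge(1+R^{-8})\Lambda_k$.

Divide these blocks into $R^2/2$ groups of $R^{22}$ blocks. There are
fewer than $R^2/2-1$ pairs. Hence there is a group $[s_k,s_l]$, with
$k\ge1$ and $l=k+R^{22}$, such that every pair that collides in it has
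already collided in $[s_0,s_k]$. Set
$$\Lambda=\Lambda_l-\Lambda_k\aand D=\|v(s_l)-v(s_k)\|.$$
By Bernoulli's inequality,
\begin{equation}\label{growth}
\Lambda\ge R^{14}\Lambda_k>0.
\end{equation}

We estimate $D$ from below. By (\ref{cluster}), applied to the block
$[s_0,s_k]$, internal pairs have relative speed at most $5n\Lambda_k$ at
the time $s_k$. Hence at the time $s_l$ their relative speed is at most
$5n\Lambda_k+\sqrt2D$. By (\ref{incr}),
$$2R^{-3}\Lambda\le\sqrt2\,R^3D+\tfrac12R^{-3}\mu^2n^2
\big(10n\Lambda_k+\sqrt2D\big)\le2R^3D+\Lambda_k.$$
Together with (\ref{growth}), this gives
\begin{equation}\label{lower}
D\ge R^{-6}\Lambda/2.
\end{equation}

Now we estimate $D$ from above. We claim that if a pair $e$ collides at a
time $t\in[s_k,s_l]$, then
\begin{equation}\label{supply}
\langle v(s_k),\nu_e(x(t))\rangle\ge-5n\Lambda_k-R^{-16}\Lambda.
\end{equation}
Set $w=\dot z_e(s_k)$. The left-hand side is equal to $w\cdot z_e(t)/r_e$.
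If $e$ is internal, then $|w|\le5n\Lambda_k$, and we are done. Let $e$ be
external. It has collided in $[s_0,s_k]$, so by Corollary~\ref{return}
and (\ref{const}),
$$w\cdot z_e(s_k)=|z_e(s_k)|\,\dot g_e(s_k)\ge-4r_e\Lambda_k.$$
On $[s_k,t]$ we have
$$w\cdot\dot z_e=\tfrac14|\dot z_e+w|^2-\tfrac14|\dot z_e-w|^2\ge-\Lambda^2.$$
Moreover, $\Lambda(t-s_k)\le\ell\le R^{-16}r_e$ by (\ref{big}).
Integrating, we get
$w\cdot z_e(t)\ge-4r_e\Lambda_k-R^{-16}r_e\Lambda$, which proves the
claim.

Since $\|v(s_l)\|=\|v(s_k)\|$, we have
$D^2=-2\langle v(s_k),v(s_l)-v(s_k)\rangle$. By (\ref{law}), the vector
$(v(s_l)-v(s_k))/\Lambda$ is a convex combination of the normals that
appear in (\ref{supply}). Using also (\ref{growth}), we obtain
$$D^2\le2\Lambda\big(5n\Lambda_k+R^{-16}\Lambda\big)\le R^{-13}\Lambda^2.$$
Since $R>4$, this contradicts (\ref{lower}).
\end{proof}

Now we drop the assumption (\ref{big}) and state the inductive step.

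\begin{theorem}\label{step}
Let $J$ be a concatenation of $R^{26}$ blocks admissible for a scheme
$(F,\cL)$. Then at least one of the following holds.
\begin{itemize}
\item[(a)] Some external pair $e$ collides in $J$ and satisfies
$r_e\le R^{16}\ell(J)$.
\item[(b)] There is a link $L=(i,j,A)\notin\cL$, where $A$ is a cluster,
such that $(F,\cL\cup\{L\})$ is a scheme and $J$ is admissible for it.
Moreover, at most $4^d$ links of this scheme have the third entry $A$.
\end{itemize}
\end{theorem}

\begin{proof}
If (a) fails, then (\ref{big}) holds, and we can use the notation
introduced above. Let $e=\{i,j\}$, with $r_i\le r_j$, be the pair from
Proposition~\ref{turn}. Let $A$ be the cluster containing $i$, and set
$L=(i,j,A)$.

By condition (\ref{adm2}), a ball from a cluster with more than one
element has radius at most $5\ell$. Since $r_j>R^{16}\ell/2$, the cluster
containing $j$ is $\{j\}$. Therefore for every $y\in X$
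$$\langle y,\phi_L(q)-P\nu_e(q)\rangle=\sum_{a\in A}\frac{m_a}{m_A}
(y_a-y_j)\cdot\big(u_{aj}(q)-u_{ij}(q)\big).$$
By (\ref{cluster}) and (\ref{big}), for $a\in A$ we have
$$|u_{aj}(q)-u_{ij}(q)|\le\frac{2|q_a-q_i|}{|q_i-q_j|}\le10nR^{-16}.$$
Hence $\|\phi_L(q)-P\nu_e(q)\|\le R^{-7}$. This implies the inequality
required of $L$ in condition (\ref{adm3}). Since $\|c\|\le R$, it also
gives
$$\langle c,\phi_L(q)\rangle\le R^{-2}/2+R^{-6}\le R^{-2}.$$
By Lemma~\ref{cut}, adding $\phi_L(q)$ to $\Phi(q)$ multiplies the
measure of $K(\Phi(q))$ by at most $2/3$. In particular,
$\phi_L(q)\notin\Phi(q)$, so no link of $\cL$ has the same $j$ and $A$ as
$L$. Thus $(F,\cL\cup\{L\})$ is a scheme, and $J$ is admissible for it
with the base point $q$.

It remains to count the links $(i',j',A)$ of the new scheme. Their
indices $j'$ are distinct. Their pairs are external and collide in $I$.
Let $r$ be the smallest of the radii $r_{j'}$. By (\ref{big}),
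$r>R^{16}\ell/2$. We have $r_{i'}\le r$ for all these links: if $A$ has
one element, this follows from the definition of a link, and otherwise
$r_{i'}\le5\ell$. By (\ref{const}) and (\ref{cluster}), in the
configuration $q$ the distance from the point $q_i$ to the ball $j'$ is
at most $5n\ell+r_{i'}+\ell\le2r$. Hence the ball $j'$ contains a ball of
radius $r$ that lies within the distance $4r$ from $q_i$. These balls
have disjoint interiors, so there are at most $4^d$ of them.
\end{proof}

\section{Results on the number of collisions}\label{sec_results}

We will say that a scheme is an \emph{extension} of $(F,\cL)$ if it is
obtained either by adding an external pair to $F$, or by adding to $\cL$
a link with the properties listed in Theorem~\ref{step}~(b).

\begin{lemma}\label{chain}
If the trajectory has at least $R^{36k}$ collisions, then there are $k$
successive extensions of the scheme $(\emptyset,\emptyset)$ such that the
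last one has an admissible block.
\end{lemma}

\begin{proof}
Every block containing a collision is admissible for
$(\emptyset,\emptyset)$. Therefore it suffices to show that if a scheme
$(F,\cL)$ has $R^{36}N$ admissible blocks with disjoint interiors, then
some extension of it has $N$ such blocks.

Enlarging the blocks, we may assume that they are consecutive. We join
them into $R^{10}N$ concatenations of $R^{26}$ blocks and apply
Theorem~\ref{step} to each concatenation. The outcome is a pair in case
(a), and a link determined by an ordered pair in case (b). There are at
most $2n^2$ possible outcomes, so at least $(R^8+2)N$ concatenations have
the same one. If it is a link, we are done.

If it is a pair $e$, we divide $(R^8+2)N$ of those concatenations, in
their order, into $N$ groups of $R^8+2$. For each group we take the
smallest block containing it. By Lemma~\ref{tight}, $e$ is tight on these
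$N$ blocks. Hence they are admissible for $(F\cup\{e\},\cL)$.
\end{proof}

\begin{theorem}\label{main}
Consider $n\ge2$ hard balls of arbitrary radii in $\R^d$, and let the
ratio of any two masses be at most an integer $\mu$. Then the number of
collisions is less than
$$\exp\big(300\min(\mu,d)\,n\log^2(100\mu n)\big).$$
In particular, for equal masses it is less than
$\exp\big(300\,n\log^2(100n)\big)$ in every dimension.
\end{theorem}

\begin{proof}
Assume that a scheme $(F,\cL)$ has an admissible block. By condition
(\ref{adm3}) and Proposition~\ref{large},
$(2/3)^{|\cL|}\ge R^{-3\kappa n}$, so $|\cL|\le7.5\,\kappa n\log R$. The
forest $F$ has fewer than $n$ edges, and $\log R>5$. Hence
$|F|+|\cL|<8\kappa n\log R$.

Each extension increases $|F|+|\cL|$ by 1. By Lemma~\ref{chain}, the
number of collisions is less than $R^{36k}$, where
$k=\lceil8\kappa n\log R\rceil$. Since $\kappa n\log R>10$, we have
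$36k\le300\,\kappa n\log R$.
\end{proof}

In a fixed dimension we can count the links in another way and save one
logarithm.

\begin{theorem}\label{fixed}
Under the assumptions of Theorem~\ref{main}, the number of collisions is
less than $(100\mu n)^{81\cdot4^dn}$.
\end{theorem}

\begin{proof}
In a sequence of extensions of $(\emptyset,\emptyset)$ at most $n-1$
edges are added to the forest. Each of them creates one new cluster, so
at most $2n-1$ sets ever occur as clusters. Each of these sets is the
third entry of at most $4^d$ links. Thus the number of extensions is less
than $k=(2\cdot4^d+1)n$. By Lemma~\ref{chain}, the number of collisions
is less than $R^{36k}$, and $36k\le81\cdot4^dn$.
\end{proof}

Let $N(n,d,\mu)$ be the maximal number of collisions of $n$ balls of
arbitrary radii in $\R^d$ with the ratio of masses at most $\mu$. By
Theorem~1.1 of \cite{BI}, for $n\ge3$ there is a trajectory of $n$
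identical balls in $\R^3$ with at least $2^{\lfloor n/2\rfloor}$
collisions. Combining this with Theorem~\ref{main}, we get the answer to
the question from the introduction.

\begin{corollary}\label{exponent}
For every $\mu$ there is a constant $C$ such that for all $n\ge3$ and
$d\ge3$
$$\lfloor n/2\rfloor\log2\le\log N(n,d,\mu)\le Cn\log^2n.$$
In particular,
$$\lim_{n\to\infty}\frac{\log\log N(n,d,\mu)}{\log n}=1$$
uniformly in $d\ge3$.
\end{corollary}

\end{document}
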